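# Scattering States and Bound States of General Relativity in the (2,2)-Splitting of Spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Polyakov gauge of the (2,2) Kaluza-Klein formalism, one of Einstein's equations is a zero-energy Schrödinger equation whose potential is built from the sigma field. We study its bound states and scattering states together with the remaining field equations, without symmetry or smallness assumptions. For bound states there is no obstruction: any expanding sphere in any vacuum spacetime can be joined by a vacuum null hypersurface to any contracting sphere in any other, to any finite order. It follows that there are closed vacuum universes in which a light cone reconverges exactly to a point. For scattering states there are infinitely many obstructions. The mass aspect of a complete light cone must have non-negative integral against every weight $\omega>0$ with $1+\Delta\ln\omega\ge0$. Conversely, an asymptotically flat null hypersurface that satisfies these inequalities with a positive margin agrees near infinity, to any finite order, with a vacuum light cone.

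## I. Introduction

Yoon [1] described general relativity as a (1+1)-dimensional gauge theory whose gauge group consists of the diffeomorphisms of a 2-dimensional fibre. In the Polyakov gauge, time is the affine parameter $v$ of a null congruence, and the free field is a sigma field $\rho_{ab}$. The area radius $\psi$ obeys $\partial_v^2\psi+\kappa^2\psi=0$, with $\kappa^2$ quadratic in $\partial_v\rho_{ab}$. Yoon expected solutions of scattering type to describe asymptotically flat spacetimes, and bound states to describe closed universes. The Schrödinger equation alone cannot settle this, because the sigma field also drives the gauge field and all transverse derivatives of the metric. One must solve a two-point problem in $v$ for the whole system.

The initial value problem is well understood [2–4], and Santos [5] has recently treated the cone–worldtube problem. The two-point problem is now called characteristic gluing. Aretakis, Czimek and Rodnianski [6] solved it to second order near Minkowski space, up to ten charges and a displacement of one sphere. Czimek and Rodnianski [7] replaced the matching of charges by inequalities. Chruściel, Cong and Gray [8] reached every finite order near static backgrounds. For large data, Kehle and Unger [9] glued Minkowski space to Schwarzschild and slowly rotating Kerr spheres, and Czimek [10] has reached extremal Kerr horizons. These results concern data near exact solutions, or particular targets. Question 1 of [9] asks which spheres can be glued in general and what the obstructions are.

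We answer this question in the two regimes singled out in [1].

First, when $\psi$ rises at one end and falls at the other, gluing is always possible (Theorem 1). Both spheres are arbitrary, neither is displaced, and the map along the light rays can be prescribed. This gives strongly refocusing spacetimes, in the sense of [11], that solve the vacuum equations.

Second, we determine which asymptotically flat null hypersurfaces can be traced back to a regular vertex (Theorem 2). The criterion is the sign of one number $m_*$, and only the case $m_*=0$ is left open. Necessity extends the light-cone mass formula of Chruściel and Paetz [12].

Section II sets up the field equations. Section III shows how the sigma field controls the other fields. Bound states are treated in section IV and scattering states in section V, and section VI discusses the results. Three computations are deferred to the Appendices.

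## II. The Einstein Equations on a Null Hypersurface

The metric in the Polyakov gauge, with $A_-^a=0$, is
$$ds^2=-2\,du\,dv-2h\,du^2+\phi_{ab}(dy^a+A^adu)(dy^b+A^bdu).\tag{2.1}$$
The fibre is $S^2$, with unit round metric $q$. We write $\phi=\psi^2\rho$ and $\rho=qe^{w}$, where $w$ is symmetric and $q$-traceless. The null normals of the fibre are $L=\partial_v$ and $\underline L=\partial_u-A^a\partial_a-h\partial_v$. With a prime denoting $\partial_v$, define
$$\chi=\tfrac12\phi',\qquad \underline\chi=\tfrac12(\partial_u\phi-\mathcal L_A\phi-h\phi'),\qquad \eta_a=-\tfrac12\phi_{ab}(A^b)'.$$
Thus $\eta$ is half the Kaluza-Klein field strength. The traces of $\chi$ and $\underline\chi$ are $\theta=2\psi'/\psi$ and $\underline\theta$. A hat denotes the traceless part, and $\kappa^2=\frac12|\hat\chi|^2$.

On $\mathcal N=\{u=0\}$ consider the equations
$$\psi''+\kappa^2\psi=-\tfrac12\mu\psi,\tag{2.2}$$
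$$(\psi^2\eta)'=\psi^2\big(\tfrac12d\theta-\operatorname{div}\hat\chi+J\big),\tag{2.3}$$
$$\underline\chi'=\chi\cdot\underline\chi+\underline\chi\cdot\chi-\tfrac12\theta\underline\chi-\tfrac12\underline\theta\chi+\nabla\eta+\eta\otimes\eta-\tfrac12K\phi+\tfrac12S.\tag{2.4}$$
Here $\nabla\eta$ is symmetrized, the dot is the matrix product, and $K$ is the Gauss curvature of $\phi$. The trace of (2.4) is
$$(\psi^2\underline\theta)'=\psi^2\big(\operatorname{div}\eta+|\eta|^2-K+\tfrac12\operatorname{tr}S\big).\tag{2.5}$$
We call $T=\mu\,dv^2+2J_a\,dv\,dy^a+S_{ab}\,dy^ady^b$ the *source*. For $T=0$ these are the standard vacuum null structure equations, equivalent to equations (a), (b), (e), (f) of [1]. Sources are only an intermediate device, and all final solutions have $T=0$.

A *null segment* is a smooth metric (2.1), defined near $\{u=0,\ v_0\le v\le v_1\}$, whose Ricci tensor vanishes to infinite order on $\mathcal N$. Smooth data satisfying the constraints on two null hypersurfaces that meet in a sphere have a unique vacuum development near their full compact extent [3,4]. Hence a sphere in a vacuum spacetime, together with any smooth continuation of $\rho$ in $v$, generates a null segment for as long as $\psi>0$.

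Put $x_1=\underline\chi$. For $n\ge2$, define the traceless tensors
$$x_n=(D_{\underline L}^{\,n-2}\mathrm{Riem})(\cdot,\underline L,\cdot,\underline L),$$
where $D$ is the spacetime connection and $\underline L$ is extended geodesically. The *state of order $k$* of a section is
$$X=(w,\psi,\theta,\eta,x_1,\dots,x_k).$$
States of order one are denoted by $Y$. The following is proved in Appendix A.

**Lemma 1.** *(i) The state of order $k$ and the Taylor series of $\rho$ in $v$ determine the metric at a section to order $k-1$, up to coordinates. If $\rho$ is given on a segment, they determine it to that order along the segment.*

*(ii) On a null segment, for $n\ge2$,*
$$x_n'=\chi\cdot x_n+x_n\cdot\chi-\tfrac12\theta x_n+F_n .\tag{2.6}$$
*Here $F_n$ is a universal sum of monomials, with coefficients polynomial in $\phi$ and $\phi^{-1}$. Each monomial is of one of two kinds:*

- *$\chi$ times at least two factors $x_m$, whose indices add up to $n$;*
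- *factors $x_m$ whose indices add up to $n-1$, together with exactly two symbols, each an $\eta$ or a derivative $\partial_a$.*

We use three operations on states.

- *Rescaling* $L\to fL$, with $f(y)>0$, gives $\theta\to f\theta$, $\eta\to\eta+d\ln f$ and $x_n\to f^{-n}x_n$.
- *Magnification* $X\to R\cdot X$, induced by $g\to R^2g$ and $v\to Rv$, gives $\psi\to R\psi$, $\theta\to\theta/R$ and $x_n\to R^{2-n}x_n$.
- *Reversal* $(u,v)\to(-u,-v)$ gives $\theta\to-\theta$ and $x_n\to(-1)^nx_n$.

Segments will be built from consecutive *pieces*, with a rescaling allowed at the start of each. A rescaling changes only the affine foliation. If $\rho'=0$ near the junctions, the pieces form one smooth null segment.

## III. Control by the Sigma Field

### A. A stability lemma

Our controls are sections $c$ of a vector bundle over $S^2$. Give weight $0$ to $c,w,\psi,\theta$, weight $1$ to $\eta$, and weight $2n$ to $x_n$. Each derivative $\partial_a$ adds one to the weight. This is the counting used in [8].

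Call a map *admissible* if each output of weight $d$ is a smooth function of $y$ and of those derivatives of the inputs that have weight at most $d$. Admissible maps *converge* if these functions converge in $C^\infty$ near the jets under consideration.

Admissible maps can be composed. For large $s$ they are smooth between Sobolev spaces, when a field of weight $d$ is placed in $H^{s-d}$. Differentiating (2.2)–(2.6) in $y$ gives a closed system of ordinary differential equations for the derivatives of weight at most $d$. So, if $w(v)$ depends pointwise on the controls, the final state is an admissible function of the initial state and the controls.

A smooth $c_0$ is a *regular point* of an admissible map $F$ if $DF(c_0)$ is onto on smooth sections and has surjective principal symbol. In the symbol, an output of weight $d$ retains the derivatives of order exactly $d$.

**Lemma 2.** *Let $c_0$ be a regular point of $F$. Suppose that $F_\nu\to F$ and that $X_\nu\to F(c_0)$ in $C^\infty$. For large $\nu$ there are regular points $c_\nu$ of $F_\nu$ with $F_\nu(c_\nu)=X_\nu$, and $c_\nu\to c_0$ in $C^\infty$.*

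*Proof.* Let $\mathcal P=DF(c_0)$, with output weights $d_i$. The operator $\mathcal P\mathcal P^*$ is elliptic in the sense of Douglis and Nirenberg, self-adjoint and injective. It is therefore an isomorphism $\bigoplus H^{s+d_i}\to\bigoplus H^{s-d_i}$.

The maps $\xi\mapsto F_\nu(c_0+\mathcal P^*\xi)$ converge in $C^1$ near zero. The inverse function theorem gives unique small solutions $\xi_\nu$, which tend to zero for every large $s$. Put $c_\nu=c_0+\mathcal P^*\xi_\nu$. For large $\nu$, the operator $DF_\nu(c_\nu)\mathcal P^*$ is still elliptic and invertible. Sufficiently differentiable solutions of smooth nonlinear elliptic systems are smooth [13], so $c_\nu$ is smooth and regular. ∎

### B. States of order one

A *subsolution* is a solution of (2.2)–(2.4) on finitely many smooth pieces, with $\psi>0$, such that:

- the states of order one match at the junctions, up to rescaling;
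- on each closed piece, $T$ is either zero or positive definite;
- on at least one piece, $\rho=q$ and $T$ is positive definite.

**Proposition 1.** *Suppose a subsolution joins $Y_0$ to $Y_1$. Then there is a family of vacuum segments, depending on the initial state $Y$ and on controls $b$, whose final state $E(Y,b)$ is admissible. The map $E(Y_0,\cdot)$ has a regular point $b_0$ with $E(Y_0,b_0)=Y_1$. The Taylor series of $w'$ at both ends may be prescribed.*

*Proof.* We first decompose the source, in the manner of Nash [14]. At each point, a positive definite form lies in the interior of the convex cone generated by the forms $(dv+p)^2$, $p\in T^*S^2$. By compactness and a partition of unity, on each positive piece
$$T=\sum_ja_j^2\,(dv+df_j)^2 .\tag{3.1}$$
The sum is finite, $f_j=f_j(y)$, and the $a_j$ are smooth and positive. The squares in (3.1) span all quadratic forms at each point.

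On the positive piece with $\rho=q$, say $[v_0,V]$, add to $w$ and to the $a_j$ finitely many profiles multiplied by control functions $b_i(y)$. The profiles for $w$ vanish at $v_0$. Elsewhere keep $w'$ and the $a_j$ fixed. We claim that suitable profiles make $b=0$ regular. The later pieces act by an admissible map with admissible inverse, so it is enough to check this at $V$.

Variations of $\mu$ produce arbitrary $\delta\psi(V)$ and $\delta\theta(V)$ pointwise. Variations of $w$ do not affect these, since $\hat\chi=0$ on this piece. At a covector $\xi\ne0$, put $W=\frac i2\,\delta w\,\xi$. The map $\delta w\mapsto W$ is bijective. The principal parts of (2.3)–(2.5) are
$$W'=-\delta\eta'-\theta\,\delta\eta,\qquad \delta(\psi^2\underline\theta)'=i\xi\cdot(\delta\eta-W),\qquad (\delta\hat{\underline\chi}/\psi)'=\psi^{-1}\,\mathrm{tf}(i\xi\otimes\delta\eta),$$
where tf is the symmetric traceless part. We may regard $\delta\eta(v)$, vanishing at $v_0$, as the free function. The final values are then equivalent to
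$$\delta\eta(V),\qquad\int\theta\,\delta\eta,\qquad \xi\cdot\!\int(2-v\theta)\,\delta\eta,\qquad\int\psi^{-1}\delta\eta .$$
These can be assigned independently. Indeed $\psi'$, $\psi-v\psi'$ and $1$ are linearly independent functions of $v$, because $\psi''<0$. By compactness of the unit cosphere bundle, finitely many profiles give a surjective symbol. The cokernel is then finite dimensional.

Any variation of the state at $V$ extends to a variation of the fields that vanishes near $v_0$. The linearized equations define $\delta T$, and (3.1) realizes it by some $\delta a_j$. So finitely many further profiles remove the cokernel, which proves the claim.

Now cut off the $a_j$ near the ends of all pieces. Also alter $w'$ so that it vanishes near the junctions and has the prescribed series at the two ends. Do this on intervals of vanishing length, keeping $a_j$ and $w'$ bounded together with their $y$-derivatives. The equations contain no $w''$ or $a_j'$, so their coefficients converge in $L^1(dv)$ and the final-state maps converge. Lemma 2 restores the value $Y_1$ at a regular point.

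Finally, Appendix B constructs rapidly oscillating sigma fields $\rho_\epsilon$, equal to $\rho$ near the ends of each piece. Their *vacuum* final-state maps converge to the map with source (3.1). A second use of Lemma 2 completes the proof. ∎

### C. States of higher order

The oscillations just introduced leave errors of unknown size in $x_2,\dots,x_k$. We cancel them by a weak wave emitted at a much smaller scale.

Let $Y_{\rm M}$ be the unit sphere of the Minkowski cone: $\phi=q$, $\theta=2$, $\eta=0$, $\underline\chi=-q/2$.

**Proposition 2.** *Let $X_0$ and $X$ be states of order $k$. Suppose that $\theta>0$ for $X_0$, and that a subsolution joins $Y_{\rm M}$ to the order-one part of $X$. Then, for all large $R$, a null segment joins $X_0$ to $R\cdot X$. The Taylor series of $w'$ at $X_0$, and at $X$ before magnification, may be prescribed.*

*Proof. Step 1: approach to a Schwarzschild sphere.* Rescale $X_0$ so that $\theta=2$, and place it at $v=1$. Take $T=0$ and $w=(1-\ln v/\ln V_1)\,w(1)$ on $[1,V_1]$. For large $V_1$ we have $v^2\kappa^2<\frac14$. The function $p=v\psi'/\psi$ satisfies $vp'=p-p^2-v^2\kappa^2$ and $p(1)=1$, so $p>\frac12$ throughout. We thus reach $\rho=q$ with $\theta>0$.

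Rescale again, so that $\psi=\psi'=\psi_1(y)$ at a new $v=1$. Choose constants with $\max\psi_1<2M<V\min\psi_1$. There is a smooth $\psi$ on $[1,V]\times S^2$ with these initial values and with
$$\psi''<0,\qquad\psi(V)=2M,\qquad\psi'(V)=0.$$
Indeed the conditions are convex and are solvable locally in $y$. Keep $\rho=q$, interpolate $\eta$ to zero, define $\mu$ and $J$ by (2.2) and (2.3), and take $S>J\otimes J/\mu$. This is a subsolution.

By Proposition 1 and Lemma 2, vacuum segments reach $\phi=4M^2q$, $\eta=0$, $\theta=\tau$ for every small constant $\tau>0$. The tensors $x_1,\dots,x_k$ converge as $\tau\to0$. As in [9], we now boost, by rescaling with $f=1/(M\tau)$. The resulting states $X^\tau$ converge in $C^\infty$ to
$$\phi=4M^2q,\qquad\theta=1/M,\qquad\eta=0,\qquad x_n=0.$$
This is the sphere $r=2M$ of an outgoing Schwarzschild cone.

*Step 2: radiation fields.* Continue from $X^\tau$, writing $v=r\ge2M$. Let $w$ be linear in controls $c$ and supported in $2M<r<4M$. At $r=4M$ rescale so that $\theta=2/r$, and keep $\rho'=0$ afterwards.

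On this last piece $\phi=r^2\gamma(y)$, and (2.3) gives $\eta_a=O(r^{-2})$. By (2.4) and (2.5), $\underline\chi/r$ converges as $r\to\infty$. Suppose that the components of $x_1,\dots,x_{n-1}$ are $O(r)$. By counting indices, a monomial of $F_n$ containing $j$ of the symbols $\chi,x_m,\eta,\partial_a$ is $O(r^{2-j})$. Lemma 1 gives $j\ge3$, so
$$(x_n/r)'=F_n/r=O(r^{-2}).$$
By induction, all the limits $\mathcal R_n=\lim x_n/r$ exist. The same bounds hold after differentiation with respect to $y$ and to the jets at $r=4M$. The limits therefore hold in the sense of admissible maps.

Shrink the state at $r=R$ by the factor $R$, and set $\tau=1/R$. As $R\to\infty$, its order-one part converges to an admissible map $Y_\infty(c)$ with $Y_\infty(0)=Y_{\rm M}$. Its higher components satisfy
$$R^{1-n}x_n\to\mathcal R_n(c),\qquad \mathcal R_n(0)=0,\qquad 2\le n\le k .$$
Appendix C shows that, for a suitable choice of controls, $c=0$ is a regular point of $(\mathcal R_2,\dots,\mathcal R_k)$.

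*Step 3: matching.* Attach to the shrunken state the family of Proposition 1 for the given subsolution. This family does not depend on $R$. Use the variables $\tilde x_n=R^{1-n}x_n$, so that $\tilde x_1=x_1$.

By Lemma 1, every monomial of $R^{1-n}F_n$, written in the $\tilde x_m$, carries a negative power of $R$. So (2.6) converges to its homogeneous part. The complete final-state map converges to
$$(b,c)\mapsto\big(E(Y_\infty(c),b),\ G_2\mathcal R_2(c),\dots,G_k\mathcal R_k(c)\big),$$
where the $G_n$ are invertible pointwise linear maps.

Since $\mathcal R_n(0)=0$, the derivative at $(b_0,0)$ is block triangular. Both diagonal blocks are onto with surjective symbol, so this point is regular. The required values $R^{1-n}x_n(X)$ tend to zero for $n\ge2$. Lemma 2 gives exact matching with $X$ for all large $R$. Magnification by $R$ finishes the proof. ∎

## IV. Bound States

**Theorem 1.** *Let $\Sigma_0$ and $\Sigma_1$ be spacelike 2-spheres in smooth vacuum spacetimes, each with a chosen future null normal. Suppose $\theta>0$ on $\Sigma_0$ and $\theta<0$ on $\Sigma_1$. For every $k$ and every diffeomorphism $\Sigma_0\to\Sigma_1$, there is a null segment from $\Sigma_0$ to $\Sigma_1$ whose generators realize that diffeomorphism and whose metric agrees to order $k$ with the given metrics at its ends.*

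*Proof.* On $[1,2]$ take
$$\rho=q,\qquad\eta=0,\qquad\psi=v-\tfrac12(v-1)^2,\qquad J=0,\qquad S=2q,$$
starting from $Y_{\rm M}$. Then $\mu=2/\psi$, so $T>0$. Also $\hat{\underline\chi}=0$, and (2.5) gives $\psi^2\underline\theta=v-2$. This subsolution ends at the order-one part of the state
$$Z:\qquad\phi=\tfrac94q,\qquad\theta=0,\qquad\eta=0,\qquad x_1=\dots=x_{k+1}=0.$$
This is a Schwarzschild bifurcation sphere, and it is invariant under reversal.

Identify $\Sigma_0$ and $\Sigma_1$ with $S^2$ compatibly with the given diffeomorphism. Let $X_0$ and $X_1$ be their states of order $k+1$. Both $X_0$ and the reverse of $X_1$ have $\theta>0$. By Proposition 2, both can be joined to $R\cdot Z$ for one large $R$. We take $w'=0$ near $R\cdot Z$, and the given Taylor series at the other ends. Reverse the second segment and attach it to the first. Lemma 1(i) gives the agreement of the metrics. ∎

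The sign and topology hypotheses are needed. Since $\psi$ is concave, $\theta$ cannot pass from negative to positive. If $\theta$ has the same sign at both ends, the two areas are ordered. For an orientable fibre of positive genus, (2.5) and the Gauss–Bonnet theorem make $\int\underline\theta\,dA$ non-decreasing. So in that case $\underline\theta>0$ cannot be joined to $\underline\theta<0$.

A bound state in the strict sense has $\psi=0$ at both ends of every generator. Such states exist with regular ends.

**Corollary.** *For every $k$ there is a globally hyperbolic vacuum spacetime of class $C^k$, with Cauchy surface $S^3$, containing points $o\ne o'$ such that every future null geodesic from $o$ passes through $o'$. The induced diffeomorphism between the spheres of null directions can be prescribed.*

*Proof.* Apply Theorem 1, at an order $k'$ much larger than $k$, to round spheres on the future cone of $o$ and the past cone of $o'$ in two copies of Minkowski space. Prolong the segment by a flat collar at each end.

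Solve the characteristic problem [4] into $0\le u\le u_0$, with flat transverse data at the first end. Solve it backwards into $-u_0\le u\le0$, with flat transverse data at the second end. By Lemma 1(i), the two solutions join to a $C^{k'}$ vacuum metric. By uniqueness, the first is flat over the first collar and the second is flat over the second collar.

The hyperboloids at squared proper time $\delta$ to the future of $o$ and to the past of $o'$ lie inside the two cones. Over the collars they are graphs $u=\delta f+O(\delta^2)$ with $\partial_vf<0$. Here $f>0$ on the first collar and $f<0$ on the second. Join them by a graph of the same form with $\partial_vf<0$ throughout. By (2.1), it is spacelike for small $\delta$. This gives vacuum Cauchy data on $S^3$.

Causal curves from points of the segment reach this hypersurface within a compact set. Its maximal development therefore contains a neighbourhood of the segment, as well as the flat regions between the cones and the hyperboloids.

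It remains to include the vertices. Take a flat ball bounded by a round sphere in the first collar, and enlarge it slightly across the cone. Its data extend to fields on $\mathbb R^3$ that are as close to Euclidean as we wish, in a high Sobolev norm. By Cauchy stability, the harmonically reduced equations can be solved backwards beyond the time of $o$. The solution is vacuum in the domain of dependence of the enlarged ball, and flat in that of the original ball. The former domain contains a neighbourhood of $o$, and it embeds in the maximal development. The same argument applies at $o'$. The null geodesics from $o$ are the generators of the segment, so they all reach $o'$. ∎

## V. Scattering States

In this section div, $\Delta$, tr and integrals over $S^2$ refer to $q$, unless indicated otherwise. An *asymptotically flat end* is a null segment, with affine parameter $r$ extending to infinity, on which
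$$\phi=r^2q+rC+O(1).$$
Here $C(y)$ is traceless. The error bound is assumed to persist under angular derivatives, and to improve by one power under each $r$-derivative. Integrating (2.3)–(2.5) gives
$$\psi=r+O(r^{-1}),\qquad\eta=\frac{\operatorname{div}C}{2r}+O\Big(\frac{\ln r}{r^2}\Big),$$
$$\psi^2\underline\theta=-r+2m+o(1),\qquad\hat{\underline\chi}=rN+N_1+o(1),\tag{5.1}$$
with smooth coefficients $m,N,N_1$ on $S^2$. Define the mass aspect $\mathcal M$ and the number $m_*$ by
$$\mathcal M=m+\tfrac12\operatorname{div}\operatorname{div}C,\qquad m_*=\inf\left\{\frac{\int\mathcal M\omega}{\int\omega}\ :\ \omega>0\text{ smooth},\ \ 1+\Delta\ln\omega\ge0\right\}.\tag{5.2}$$
The mean of $\mathcal M$ is the Bondi energy. The condition on $\omega$ says that $\omega^{-2}q$ has non-negative curvature.

A *filling of order $k\ge1$* is a null segment that starts as the light cone of a point in a smooth vacuum spacetime and, for large $r$, has the same sigma field and the same states of order $k$ as the given end.

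**Theorem 2.** *(i) If an asymptotically flat end has a filling, then $m_*\ge0$. More precisely, for every smooth $\omega>0$,*
$$2\int\mathcal M\omega=\int a\,\omega\,(1+\Delta\ln\omega)+\int_0^\infty\!ds\int|\eta^{(\omega)}|_\phi^2\,dA_\phi .\tag{5.3}$$
*Here $a(y)\ge0$ is the value of $r$ at the vertex, and $\eta^{(\omega)}$ belongs to the affine foliation $r=a+s/\omega$.*

*(ii) If $m_*>0$, the end has a filling of every finite order, which is a Minkowski cone near its vertex.*

### A. Necessity

By (2.2), the function $\psi-(r-a)\psi'$ has derivative $(r-a)\kappa^2\psi$. It vanishes at the vertex and tends to $a$ at infinity. Thus
$$a=\int_a^\infty(r-a)\,\kappa^2\psi\,dr\ \ge\ 0 .\tag{5.4}$$
Up to the sign convention, $a$ is the scattering length of the potential $-\kappa^2$.

Following [12], integrate (2.5), but now in the foliation $r=f:=a+s/\omega$. By the Gauss–Bonnet theorem, the last term of (5.3) equals
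$$\lim_{s\to\infty}\Big(4\pi s+\int\omega\,\psi^2\underline\theta_f\Big).\tag{5.5}$$
Here $\underline\theta_f$ is the expansion of the graph $r=f$ along the normal conjugate to $\partial_r$. The standard formula for a graph (compare [15]) is
$$\underline\theta_f=\underline\theta+\Delta_f f+2\langle\eta,df\rangle_\phi-\tfrac12\theta\,|df|^2_\phi,$$
where $\Delta_f$ is the induced Laplacian. Using (5.1) and $\rho^{-1}=q^{-1}-C/r+O(r^{-2})$, we find
$$\psi^2\underline\theta_f=-f(1-\Delta\ln f)+2m+\operatorname{div}C\cdot\nabla\ln f-\operatorname{div}(C\nabla\ln f)+C(\nabla\ln f,\nabla\ln f)+o(1).$$

Multiply by $\omega$ and integrate, using $\nabla\ln f\to-\nabla\ln\omega$. The last two terms cancel in the limit. The second and third give $2\int\mathcal M\omega$. Since $\omega f=s+a\omega$, the first gives
$$-4\pi s-\int a\omega(1+\Delta\ln\omega)+o(1).$$
This proves (5.3), and hence (i).

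### B. A dual form of the criterion

**Lemma 3.** *If $m_*>0$, there are a smooth function $t>0$ and a smooth one-form $P$ such that*
$$2\mathcal M>t+\Delta t+2\operatorname{div}(tP)+t|P|^2 .\tag{5.6}$$

*Proof.* The right side is convex and homogeneous in $(t,tP)$. The continuous functions that exceed some such expression therefore form an open convex cone. This cone is rotation invariant and contains all positive functions. If it does not contain $2\mathcal M$, the Hahn–Banach theorem gives a non-zero positive measure $\nu$ that is non-negative on the cone and has $\nu(\mathcal M)\le0$.

Average $\nu$ over rotations with a smooth positive kernel. The resulting smooth density $\omega>0$ is still non-negative on the cone. Since $t$ is arbitrary,
$$\omega+\Delta\omega-2P\cdot\nabla\omega+\omega|P|^2\ge0$$
for every $P$. The choice $P=d\ln\omega$ gives $1+\Delta\ln\omega\ge0$. Concentrating the kernel at the identity yields $m_*\le0$, a contradiction. ∎

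### C. Sufficiency

By Proposition 2 and a change of scale, it is enough to join a round Minkowski sphere to one distant section of the end by a subsolution.

*Step 1: arbitrary $\hat{\underline\chi}$.* Call a state *conical* if
$$\rho=q,\qquad\theta>0,\qquad\eta=d\ln\theta,\qquad\underline\theta=-2K/\theta,\tag{5.7}$$
with no condition on $\hat{\underline\chi}$. These are the Codazzi and Gauss relations for a section of the Minkowski cone. We claim that every conical state is a $C^\infty$ limit of final states of subsolutions that start at round Minkowski spheres.

Start from $Y_{\rm M}$ with $\rho=q$, $\eta=0$, and an increasing $\psi(v)$ with $\psi''<0$. Then $(\hat{\underline\chi}/\psi)'=\hat S/(2\psi)$. So a positive definite $S$ can produce any value of $\hat{\underline\chi}$. Rescale so that $\psi'=1$, continue with $T=0$, and magnify by a small factor $\delta$. We obtain a cone with
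$$\psi=r,\qquad\eta=0,\qquad\hat{\underline\chi}=rN,\qquad r^2\underline\theta=-r+O(\delta),$$
where the traceless tensor $N$ is arbitrary.

Denote the limiting vacuum solution by $Y_N(r)$. Any section of it, with any normalization, is reached by two rescalings. Its state satisfies (5.7), because (2.2), (2.3) and (2.5) do not involve $N$. Its $\hat{\underline\chi}$ is the flat value plus a positive multiple of $N$. This proves the claim.

*Step 2: a linear solution.* Fix a large $\Lambda$, and magnify the given state at $r=\Lambda/\epsilon$ by $\epsilon$. By (5.1) the result is $Y_N(\Lambda)+\epsilon\,\delta Y+o(\epsilon)$.

Linearize about $Y_N(s)$ on $1\le s\le\Lambda$. Write $z=\delta\psi$ and $e=\delta(\psi^2\underline\theta)$, and let $w,\eta,\mu,J,S$ denote first-order quantities. With $\mathcal K=\frac12\operatorname{div}\operatorname{div}w-\Delta z/s$, the equations are
$$z''=-\tfrac12s\mu,\qquad(s^2\eta)'=s^2\big(d(z/s)'-\tfrac12\operatorname{div}w'+J\big),\qquad e'=\operatorname{div}\eta-\mathcal K+\tfrac12\operatorname{tr}S .$$
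They imply
$$Q'=\tfrac12\operatorname{tr}S+s\operatorname{div}J,\qquad Q:=e+s(\operatorname{div}\eta+\mathcal K).\tag{5.8}$$
Apart from $\hat{\underline\chi}$, matching $\delta Y$ at $s=\Lambda$ means
$$z=z'=0,\qquad w=C/\Lambda,\qquad\eta=\operatorname{div}C/(2\Lambda),\qquad Q=2\mathcal M.$$

Take $t,P$ from Lemma 3. Let $\beta(s)\ge0$ be smooth, supported in $(1,2)$, with integral one. Put $w=s^{-1}C\int_1^s\beta$ and
$$\mu=\frac{2t\beta}{s^2}+\Lambda^{-4},\qquad J=\frac{2t\beta}{s}P+J_1,\qquad S=2t\beta\,P\otimes P+\Lambda^4J_1\otimes J_1+\frac{g\,q}{\Lambda-1}.$$
The one-form $J_1(y)$ and the function $g(y)$ are chosen below. This source is positive definite if $g>0$.

Solve for $z$ backwards from $\Lambda$. At $s=1$ this gives $z'-z=t+t_1$, where $t_1=O(1/\Lambda)$ is a constant. At $s=1$ impose the linearization of (5.7), namely $\eta=dt$ and $e=t+t_1+\Delta z$. Then $Q(1)=t+t_1+\Delta t$.

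If $J_1=0$, then $s^2\eta=\frac s2\operatorname{div}C-j$ for $s\ge2$, where the one-form $j$ is independent of $s$ and $\Lambda$. The choice $J_1=3j/(\Lambda^3-1)$ therefore matches $\eta$. Integrating (5.8) gives
$$Q(\Lambda)=t+\Delta t+2\operatorname{div}(tP)+t|P|^2+g+O(1/\Lambda).$$
Choose $g$ so that $Q(\Lambda)=2\mathcal M$. By (5.6), $g>0$ for large $\Lambda$. Lastly, integrate the traceless part of the linearized (2.4) backwards from its required value. Its value at $s=1$ is not restricted by (5.7).

*Step 3: the nonlinear solution.* Consider $Y_N$ plus $\epsilon$ times this linear solution. At $s=\Lambda$ it is within $o(\epsilon)$ of the given state. At $s=1$ it is within $o(\epsilon)$ of a conical state, and hence of a final state from Step 1.

Add corrections that are $o(\epsilon)$ in $C^\infty$, so that both ends match exactly. Define $T$ by (2.2)–(2.4). It equals $\epsilon$ times the source of Step 2, up to $o(\epsilon)$, so it is positive definite for small $\epsilon$. This is the required subsolution, and (ii) follows. ∎

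## VI. Discussions

We have found that the sigma field can connect any expanding sphere to any contracting one, while on a complete light cone it is limited by the inequalities $m_*\ge0$. Several points deserve comment.

First, these inequalities are strictly stronger than positivity of the Bondi mass. The weights $\omega=1+\mathbf e\cdot\mathbf x$, with $|\mathbf e|<1$ and $\mathbf x\in S^2$, give the Bondi energies in all Lorentz frames. Now take an end with $\mathcal M=1-\lambda Y_2$, where $Y_2$ is a spherical harmonic of degree two. Such an end exists because $\underline\theta$ is free initial data. Its Bondi momentum is timelike for every $\lambda$. But $\omega=e^{\delta Y_2}$ is allowed for small $\delta>0$, and it gives $m_*<0$ for large $\lambda$. This end has no filling.

Second, once $m_*>0$, the angular momentum, the news and the higher transverse derivatives impose no further condition.

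Third, [1] asks what $\kappa^2$ measures. By (5.3) and (5.4), its scattering length is a contribution to the mass, weighted by the curvature of the chosen conformal frame. For $\omega=1$ this is the formula of [12].

Finally, three questions are not settled here. The order of matching is arbitrary but finite, since the scale $R$ depends on $k$. The borderline $m_*=0$ is undecided. We also give no general criterion for two finite spheres whose expansions have the same sign.

## Appendix A: The Transport Equations

Adapt the coordinates (2.1) to a section $u=v=0$ as follows. Let $v=0$ be the transverse null hypersurface, with $u$ affine and $y$ constant along its generators. Then $h=\partial_vh=0$ and $A=0$ on $v=0$. The Riccati equation along these generators gives, for $n\ge2$,
$$x_n=-\tfrac12\partial_u^n\phi+\text{a polynomial in }\phi^{-1}\text{ and }\partial_u^m\phi,\ m<n.$$
So the state of order $k$ is equivalent to $\theta$, $\eta$ and $\partial_u^m\phi$ for $m\le k$.

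Equations (a)–(f) of [1] can be solved for $\partial_v^2\psi$, $\partial_v^2A$, $\partial_u\partial_vA$, $\partial_v^2h$ and $\partial_u\partial_v\phi$. The remaining terms have fewer $(u,v)$-derivatives, or contain an undifferentiated factor $h$. By induction on the number of $(u,v)$-derivatives, every derivative of the metric at the section is a polynomial in $\phi^{-1}$ and in the $y$-derivatives of $\eta$, $\partial_u^m\phi$ and $\partial_v^m\phi$. This is the recursion of Sachs [2].

The recursion is invariant under the scalings $(u,v,y)\to(\lambda^2u,v,\lambda y)$ and $(u,v,y)\to(u,\lambda^2v,\lambda y)$, each combined with a constant rescaling of the metric. It is therefore homogeneous for these pairs of weights:

| $\phi$ | $\partial_u$ | $\partial_v,\ \chi$ | $\partial_a,\ \eta$ | $A$ | $h$ | $x_n$ |
|---|---|---|---|---|---|---|
| $(0,0)$ | $(2,0)$ | $(0,2)$ | $(1,1)$ | $(1,-1)$ | $(2,-2)$ | $(2n,0)$ |

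A derivative of the metric of order at most $k-1$ has first weight at most $2k$. It therefore involves only $x_1,\dots,x_k$. Along $\mathcal N$, the same equations and their $u$-derivatives are ordinary differential equations in $v$, to which the first weight still applies. This proves (i).

The quantity $x_n'$ is a geometric expression in the metric jets, so it may be evaluated in adapted coordinates. Its weights are $(2n,2)$. The second weight permits either one factor $\chi$ or two symbols from $\partial_a,\eta$. The first weight then fixes the sum of the indices of the factors $x_m$.

The only monomials containing $x_n$ itself have the form $\chi x_n$. Since $x_n=-\partial_u^{n-1}\underline\chi$ up to lower terms, they are found by differentiating (2.4) $n-1$ times in $u$. Using $\operatorname{tr}x_n=0$ gives (2.6).

## Appendix B: Replacing the Source by Gravitational Waves

High-frequency waves act as null dust [16]. Here we need this fact for the hypersurface equations, for waves that cross $\mathcal N$ obliquely, with convergence of all angular derivatives.

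A traceless symmetric tensor on $S^2$ must vanish somewhere, so we use several polarizations, as in [9]. Choose $q$-traceless symmetric tensors $\tau_i$ with $\sum|\tau_i|^2=1$, and rationally independent frequencies $\nu_{ij}$. Put
$$\rho_\epsilon=q\,e^{w/2}e^{\epsilon B}e^{w/2},\qquad B=\sum_{i,j}\frac{\sqrt8\,a_j}{\nu_{ij}}\,\tau_i\cos\vartheta_{ij},\qquad\vartheta_{ij}=\frac{\nu_{ij}(v+f_j)}{\epsilon}.$$
A dot denotes $\sum\nu_{ij}\,\partial/\partial\vartheta_{ij}$, and $\langle\cdot\rangle$ is the mean over the phases.

Consider expansions $\sum\epsilon^mU_m(v,y,\vartheta)$ whose coefficients are trigonometric polynomials, with oscillating parts vanishing near the ends of the piece. We require that the remainder after order $m$ have $j$-th derivatives $O(\epsilon^{m+1-j})$.

Suppose $U'=\mathsf aU+\mathsf b$, with smooth initial values. Suppose $\mathsf a$ starts at order $0$, $\mathsf b$ starts at order $-1$, and $\langle\mathsf b_{-1}\rangle=0$. Then $U$ has such an expansion, with
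$$\dot U_0=\mathsf b_{-1},\qquad\langle U_0\rangle'=\langle\mathsf a_0U_0+\mathsf b_0\rangle.\tag{B.1}$$
Indeed, the dot is invertible on trigonometric polynomials of mean zero. This determines the oscillating part at each order, and a linear ordinary differential equation determines the mean. Gronwall's inequality, applied also to the differentiated equation, bounds the remainder.

At the end of the piece no oscillating terms remain, so $U\to\langle U_0\rangle$ in $C^\infty$ there. This holds smoothly in any finite set of parameters. Taking the jets of the inputs as parameters gives convergence of admissible maps.

We apply (B.1) successively to (2.2), (2.3) and (2.4) with $T=0$. Different waves do not mix in quadratic means, so we compute with a single wave. Regard its $B$ as a $\phi$-traceless tensor, and put $p=df_j$ and $\mu_0=\frac14\langle|\dot B|^2\rangle$. The values of $\mu_0$ for a given $j$ add up to $a_j^2$.

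The leading oscillation of $\chi$ is $\frac12\dot B$. Hence $\langle\kappa^2\rangle$ gains $\mu_0/2$. The oscillations of $\psi$ and $\theta$ are $O(\epsilon^2)$ and $O(\epsilon)$ respectively.

With $\mathring\nabla$ the connection of $q$,
$$\psi^2(\operatorname{div}\hat\chi)_a=\mathring\nabla_b(\psi^2\hat\chi^b{}_a)-\tfrac12\psi^2\hat\chi^{bc}\mathring\nabla_a\phi_{bc}.$$
Means commute with derivatives, so (2.3) gains $J=\mu_0p$. The leading oscillation of $\eta$ is $-\frac12\dot Bp$.

Next, $\psi^2K-1$ is the divergence of an expression linear in $\mathring\nabla\phi$. Its mean therefore has no correction at order zero. The leading term of $K$ is $\ddot B(p,p)/(2\epsilon)$. By (B.1), the leading oscillation of $\underline\chi$ is
$$-\tfrac14|p|^2\dot B-\tfrac12\dot B(p,p)\phi .$$
Let $\Pi=\langle\dot B(p,p)\dot B\rangle$. Using $\dot B\cdot\dot B=\frac12|\dot B|^2\phi$, the additional means in (2.4) are:

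| Terms of (2.4) | Additional mean |
|---|---|
| linear in $\underline\chi$ | $-\frac12\mu_0\lvert p\rvert^2\phi-\frac14\Pi$ |
| $\nabla\eta$ | $\mu_0\,p\otimes p-\frac14\Pi$ |
| $\eta\otimes\eta$ | $\frac12\mu_0\lvert p\rvert^2\phi-\frac12\mu_0\,p\otimes p+\frac14\Pi$ |
| $-\frac12K\phi$ | $\frac14\Pi$ |

Their sum is $\frac12\mu_0\,p\otimes p$. Each wave thus contributes $\mu_0(dv+p)^2$ to the source, and the total is (3.1).

## Appendix C: Radiation Fields on the Schwarzschild Cone

That a non-zero mass removes the higher conservation laws is known from the linear theory underlying [8]. We prove the version needed here with a Hertz potential of the type introduced in [17].

Let $f=1-2M/r$, so that $h=f/2$. Let $\mathsf Y$ be a traceless tensor harmonic of degree $\ell\ge2$, and put $\lambda=(\ell-1)(\ell+2)$. On the unit sphere, $\mathrm{tf}\,\nabla\operatorname{div}\mathsf Y=-\frac12\lambda\mathsf Y$. The tensor $\mathrm{tf}\,\nabla\nabla\operatorname{div}\operatorname{div}\mathsf Y$ equals $\frac12\lambda(\lambda+2)\mathsf Y$ for even parity and vanishes for odd parity.

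Take
$$\delta\phi=r^2w\,\mathsf Y,\qquad\delta A=a\operatorname{div}\mathsf Y,\qquad\delta h=b\operatorname{div}\operatorname{div}\mathsf Y,$$
where $w,a,b$ now denote functions of $(u,r)$. Then $\delta\hat{\underline\chi}=r^2\sigma\mathsf Y$, with $2\sigma=\partial_uw-\frac12fw'+\lambda a$. Equation (2.2) holds trivially. Equations (2.3) and (2.4) hold if
$$(r^4a')'=r^2w',\qquad4(r\sigma)'=\lambda ra'+fw',\qquad2(r^2a+2rb)'=r^2a'+w .$$
Direct substitution shows that these are solved by
$$w=\frac{(r^4\Phi')'}r,\qquad a=(r\Phi)',\qquad b=-\frac{r\Phi}2,\qquad\sigma=\frac{r^2}2\partial_u\Phi'+\frac\lambda4(r\Phi)',$$
provided that $\Phi$ satisfies Teukolsky's equation
$$2\partial_u\Phi'=f\Phi''+\Big(\frac4r-\frac{10M}{r^2}\Big)\Phi'-\Big(\frac\lambda{r^2}+\frac{6M}{r^3}\Big)\Phi .\tag{C.1}$$

Prescribe $\Phi'(0,r)=g(r)$, supported in $(2M,4M)$. Solve (C.1) as a formal series in $u$ that vanishes near $r=2M$. The remaining linearized Einstein equations follow from the Bianchi identity. By uniqueness, this is the linearization of the segment in Step 2 of Proposition 2.

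The Riccati equation along $\underline L$ gives
$$\delta x_2=-r^2\Big(\partial_u-\frac f2\partial_r-\frac fr+\frac M{r^2}\Big)\sigma\,\mathsf Y+\mathrm{tf}\,\nabla\nabla\delta h=\frac r8\big(12M\partial_u\Phi\mp\lambda(\lambda+2)\Phi\big)\mathsf Y,$$
with the upper sign for even parity. This curvature component is gauge and frame invariant at first order on Schwarzschild. Hence $\delta x_{n+2}$ is its $n$-th affine derivative along the ingoing background geodesics.

Each $\partial_u^n\Phi(0,r)$ is a polynomial in $1/r$ for $r\ge4M$. Call its limit $\Phi_n$. Only the $u$-derivatives survive as $r\to\infty$, so
$$\delta\mathcal R_{n+2}=\tfrac18\big(12M\Phi_{n+1}\mp\lambda(\lambda+2)\Phi_n\big)\mathsf Y .\tag{C.2}$$

Multiply (C.1) by $r^{-j}$ and integrate by parts. This gives $\Phi_n=\int W_n\,g\,dr$, where $W_0=1$, $W_{n+1}=\mathcal TW_n$, and
$$\mathcal T r^{-j}=\frac{(j+1)(j+4)-\lambda}{2(j+1)}\,r^{-j-1}-M\,\frac{(j+3)(j+5)}{j+2}\,r^{-j-2}.$$
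Since $M\ne0$, $W_n$ has degree exactly $2n$ in $1/r$. The kernels in (C.2), for $0\le n\le k-2$, therefore have the distinct degrees $2n+2$. They are linearly independent for every $\ell$ and either parity.

Choose $g_0,\dots,g_{2k-2}$ supported in $(2M,4M)$, with $\int g_jr^{-i}dr=\delta_{ij}$ for $0\le i\le2k-2$. Take as controls traceless tensors $c_j(y)$, entering the sigma field as $\sum_jr^{-1}(r^4g_j)'c_j$. By the independence just shown, the linearized map is onto on every harmonic.

The part of $\delta\mathcal R_{n+2}$ of differential order $2n+4$ is that of
$$\mp\frac{\lambda(\lambda+2)}{8\,n!}\Big(-\frac\lambda2\Big)^nc_n .$$
Here $\lambda$ stands for a Laplace-type operator. The factor $\mp\lambda(\lambda+2)$ stands for a fourth-order operator whose square $\lambda^2(\lambda+2)^2$ is elliptic. So the principal symbol is surjective and the range is closed. The range contains all harmonics, so the map is onto, and $c=0$ is a regular point.

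## References

1. J. H. Yoon, *4-Dimensional Kaluza-Klein approach to general relativity in the (2,2)-splitting of spacetimes*, gr-qc/9611050.
2. R. K. Sachs, J. Math. Phys. **3**, 908 (1962).
3. A. D. Rendall, Proc. R. Soc. Lond. A **427**, 221 (1990).
4. J. Luk, *On the local existence for the characteristic initial value problem in general relativity*, arXiv:1107.0898.
5. J. E. Santos, *Symmetric hyperbolicity for Bondi–Sachs cone–worldtube evolution*, arXiv:2612.00157.
6. S. Aretakis, S. Czimek and I. Rodnianski, arXiv:2107.02441; arXiv:2107.02449.
7. S. Czimek and I. Rodnianski, *Obstruction-free gluing for the Einstein equations*, arXiv:2210.09663.
8. P. T. Chruściel, W. Cong and F. Gray, *Characteristic gluing with Λ: III. High-differentiability nonlinear gluing*, arXiv:2407.03903, and references therein.
9. C. Kehle and R. Unger, *Event horizon gluing and black hole formation in vacuum: the very slowly rotating case*, arXiv:2304.08455.
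10. S. Czimek, *Characteristic gluing to extremal Kerr horizons and the third law of black hole thermodynamics in vacuum*, arXiv:2610.35836.
11. V. Chernov, P. Kinlaw and R. Sadykov, arXiv:1005.5075; see also F. Bauermeister, arXiv:2503.23565.
12. P. T. Chruściel and T.-T. Paetz, *The mass of light-cones*, arXiv:1401.3789.
13. A. Douglis and L. Nirenberg, Comm. Pure Appl. Math. **8**, 503 (1955).
14. J. Nash, Ann. Math. **60**, 383 (1954).
15. M. Mars and A. Soria, *The asymptotic behaviour of the Hawking energy along null asymptotically flat hypersurfaces*, arXiv:1506.01545.
16. R. A. Isaacson, Phys. Rev. **166**, 1272 (1968); Y. Choquet-Bruhat, Commun. Math. Phys. **12**, 16 (1969); G. A. Burnett, J. Math. Phys. **30**, 90 (1989); J. Luk and I. Rodnianski, *High-frequency limits and null dust shell solutions to the Einstein equations*, arXiv:2009.08968.
17. S. A. Teukolsky, Astrophys. J. **185**, 635 (1973); P. L. Chrzanowski, Phys. Rev. D **11**, 2042 (1975); L. S. Kegeles and J. M. Cohen, Phys. Rev. D **19**, 1641 (1979).
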